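\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=0.9in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\B}{\mathbf B}
\newcommand{\p}{\mathbf p}
\newcommand{\bH}{\mathbf H}
\newcommand{\bD}{\mathbf D}
\newcommand{\bE}{\mathbf E}
\newcommand{\bG}{\mathbf G}
\newcommand{\bW}{\mathbf W}
\newcommand{\bI}{\mathbf I}
\newcommand{\bJ}{\mathbf J}
\newcommand{\be}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\dV}{\,d\|V\|}
\DeclareMathOperator{\dist}{dist}
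\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\cost}{cost}

\begin{document}
\title[The contact set of a stationary varifold]{Quantitative unique continuation and the contact set of a stationary varifold with a minimal surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $V$ be a stationary integral varifold and $\cM$ a minimal surface, both of dimension $m$ in $\R^{m+n}$. Suppose that they share a point near which they do not coincide. We show that the order of contact $d$ is finite and that, in small balls of radius $r$, the set where $V$ meets $\cM$ with full density has $(m-1)$-dimensional measure at most $Cd^\alpha r^{m-1}$. For $m=2$ we obtain the sharp exponent $\alpha=1$. The estimates hold for the Minkowski content and are uniform in terms of a doubling index.
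\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Nontrivial solutions of second order elliptic equations vanish to finite order, and Almgren's frequency function \cite{Alm} turns this fact into a doubling inequality \cite{GL}. The growth of a solution also controls the size of its zero set. Hardt and Simon \cite{HS} proved that in small balls around a zero of order $d$ the zero set has measure at most $Cd\,r^{m-1}$. At a fixed scale the known bounds are linear in the doubling index for analytic coefficients \cite{DF1,Lin} and polynomial for smooth ones \cite{Log}.

Brena and Decio \cite{BD} proved that an area minimizing current which has contact of infinite order with a minimal surface $\cM$ is locally a multiple of $\cM$. They asked whether there is a bound of Hardt--Simon type for the intersection with $\cM$ (their Question 1). They also asked whether stationarity can replace minimality (their Question 2, restated as \cite[Conjecture 1.5]{BDD}). We address the first question in the generality of the second.

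Throughout, $m\ge2$ and $n\ge1$. We write $\Theta$ for the density of the varifold $V$, and $|\cM|$ for the varifold given by $\cM$ with multiplicity one.

\begin{thm}[Size of the contact set]\label{main}
Let $\cM\subseteq\R^{m+n}$ be a smooth $m$-dimensional minimal surface, and let $V$ be an $m$-dimensional stationary integral varifold in a neighbourhood of $0\in\cM\cap\spt V$. Set $Q=\Theta(0)$ and
\[
Z=\{x\in\cM:\Theta(x)\ge Q\},\qquad
d=\limsup_{r\searrow0}\frac{1}{2\log r}\log\Big(r^{-m}\int_{\B_r}\dist^2(z,\cM)\dV\Big).
\]
Assume that $V$ does not coincide with $Q|\cM|$ in any neighbourhood of $0$. Then $1\le d<\infty$. Moreover, for all sufficiently small $r$ and all $\rho\le r$, the set $Z\cap\B_r$ can be covered by $Cd^\alpha(r/\rho)^{m-1}$ balls of radius $\rho$. In particular,
\[
\cH^{m-1}(Z\cap\B_r)\le Cd^\alpha r^{m-1}.
\]
The constants $C$ and $\alpha$ depend only on $m,n,Q$. If $m=2$, then $\alpha=1$.
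\end{thm}

The hypothesis of \cite[Theorem 1.1]{BD} says that $d=\infty$. Its local conclusion is therefore the first assertion above, for the varifold of an area minimizing current. When $V$ consists of $Q$ smooth sheets over $\cM$, the set $Z$ is their common zero set.

Theorem \ref{main} follows from an estimate at a definite scale, in which the smallness threshold does not depend on the order of contact.

\begin{ass}\label{ass}
$Q\ge1$ is a real number. The minimal surface $\cM$ is the graph of a map $\Psi:\R^m\supseteq B_2\to\R^n$ with $\Psi(0)=0$ and $\|\Psi\|_{C^3}\le\eps_0$. The integral varifold $V$ is stationary in $\B_1$, and $\|V\|(\B_1)\le(Q+\eps_0)\omega_m$. We set $Z=\{x\in\cM:\Theta(x)\ge Q\}$.
\end{ass}

\begin{thm}[Uniform estimates]\label{unif}
There are $\eps_0,C,\alpha>0$ depending only on $m,n,Q$, with $\alpha=1$ if $m=2$, such that the following holds under Assumption \ref{ass}. Let $r\le\eps_0^2$, suppose that $\spt V\cap\B_r\not\subseteq\cM$, and set
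\[
\cN=\cN(r)=1+\log\frac{\int_{\B_{20r}}\dist^2(z,\cM)\dV}{\int_{\B_r}\dist^2(z,\cM)\dV}.
\]
\begin{itemize}
\item[(a)] For $x\in Z\cap\B_r$ and $0<s\le r$,
\[
0<\int_{\B_{2s}(x)}\dist^2(z,\cM)\dV\le e^{C\cN}\int_{\B_s(x)}\dist^2(z,\cM)\dV.
\]
\item[(b)] For $\rho\le r$, the set $Z\cap\B_r$ can be covered by $C\cN^\alpha(r/\rho)^{m-1}$ balls of radius $\rho$.
\end{itemize}
\end{thm}

The exponent $\alpha=1$ cannot be lowered, and the density condition in $Z$ cannot be dropped.

\begin{ex}
For $j\ge3$ let $\cM_j\subseteq\mathbb C\times\R\subseteq\mathbb C^2$ be the Enneper surface parametrized near $0$ by
\[
\zeta\mapsto\Big(\zeta-\frac{\bar\zeta^{2j-1}}{2j-1},\ \frac2j\operatorname{Re}\zeta^j\Big).
\]
It meets the plane $\{z_2=0\}$ in $2j$ arcs issuing from the origin. If $V$ is this plane, then $d=j$ and $\cH^1(Z\cap\B_r)=(2j+o(1))r$. Products with $\R^{m-2}$ show that $\alpha\ge1$ in every dimension.

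Now let $T$ be the area minimizing current given by the complex curve $\{z_2(z_2-z_1^2)=0\}$. Then $Q=d=2$ for every $j$, while $\spt T\cap\cM_j$ contains the same $2j$ arcs. So the measure of the whole intersection cannot be bounded in terms of the order of contact.
\end{ex}

The closest earlier results are in two recent preprints of OpenAI. They show that the singular set of a stationary integral varifold is $\cH^m$-null \cite{OA1} and has dimension at most $m-1$ \cite{OA2}; see \cite{HiS,KMW} for bounds under additional hypotheses. These theorems do not give finiteness of $\cH^{m-1}(Z)$. The Minkowski estimates of Naber and Valtorta \cite{NV} concern the points at which $V$ stays a definite distance from every plane, and they degenerate as $V$ approaches $Q|\cM|$. Apart from classical facts, our only input is the signed excess estimate of \cite{OA1} with its accompanying mass estimate, stated as Theorem \ref{signed} below.

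\subsection{Short outline of the proof}
In Part \ref{p1} we attach a frequency function to each point of $Z$. The smoothed weights come from \cite{DS}, and the use of signed excess in a frequency argument comes from \cite{OA1}. The error in the signed excess estimate beats every power of the logarithm of the height. This allows us to work on thin annuli and to obtain almost sharp monotonicity for arbitrarily large frequencies.

When the frequency is bounded, its variation controls the distance of $Z$ from hyperplanes, as in \cite{NV,DMSV}. Those papers then apply a discrete Reifenberg theorem and a covering argument. We use instead a short computation with the entropy along the heat flow (Lemma \ref{entropy}).

In Part \ref{p2} we treat large frequencies. A Carleman identity shows that limits of the normalized logarithm of the height satisfy, in the viscosity sense, an inequality dual to H\"ormander's pseudoconvexity condition \cite{Hor}. The polynomial bound then follows the scheme of Logunov \cite{Log}, with Proposition \ref{pinched} in the role of his simplex and hyperplane lemmas. For $m=2$ the limits are subharmonic, even after a large linear function has been subtracted, and this gives the linear bound. For linear equations the special role of two dimensions is well known, see \cite{DF2,NPS}.

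The main theorems are deduced from these results in Section \ref{s:main}. Each Part lists its statements first and ends with their proofs.

\subsection{Future directions}
We leave two natural questions open.

\noindent\textbf{Question 1.} Can one take $\alpha=1$ when $m\ge3$? We have neither a proof nor a counterexample. In these dimensions the inequality of Proposition \ref{visc} is weaker than subharmonicity.

\noindent\textbf{Question 2.} If $\cH^m(\spt V\cap\cM)=0$, does the whole intersection have locally finite $\cH^{m-1}$ measure?

\section{Notation, height and excess}

Assumption \ref{ass} is in force from now on. The constants $C,c$ depend on $m,n,Q$ but never on $\eps_0$, which is chosen last. All centres lie within $C\eps_0$ of the origin and all radii are at most $C\eps_0$. In this region each derivative of $\Psi$ is $O(\eps_0)$, by elliptic regularity.

We use graph coordinates on $\cM$. Ambient balls, coordinate discs and geodesic balls are denoted by $\B_r$, $B_r$ and $\cB_r$ respectively. The monotonicity formula \cite{All,Sim} gives $\|V\|(\B_r(z))\le Cr^m$ and
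\begin{equation}\label{pinch}
Q\le\frac{\|V\|(\B_r(x))}{\omega_mr^m}\le Q+C\eps_0\qquad\text{for }x\in Z.
\end{equation}

Let $\p$ be the nearest point projection onto $\cM$ and put $y=z-\p(z)$, so that $|y|=\dist(z,\cM)$. Functions and fields on $\cM$ are tacitly composed with $\p$. For $x\in\cM$ define
\[
\varrho_x(z)^2=d_\cM(\p(z),x)^2+|y|^2.
\]
Then $\varrho_x=(1+O(r))|z-x|$ on $\B_r(x)$.

A vector at $z$ is \emph{horizontal} if it lies in $T_{\p(z)}\cM$. Let $P$ be the projection onto $T_zV$ and $P^\perp=\mathrm{Id}-P$. Let $\mathsf S$ be the form $(a,a')\mapsto P^\perp a\cdot a'$ on horizontal vectors, and let $\be=\tr\mathsf S$ be the tilt. Then $|P^\perp a|\le\sqrt\be\,|a|$ for horizontal $a$, and $|Py|\le\sqrt\be\,|y|$.

Let $A_y$ be the shape operator of $\cM$ in the direction $y$, and $J_y=\mathrm{Id}-A_y$. The ambient gradient of a function $f$ on $\cM$ is $J_y^{-1}\nabla f$. For a tangent field $X$ on $\cM$ we have
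\begin{align}
\dv_Py&=\be+O(|y|\be+|y|^2),\label{divy}\\
\dv_P(J_yX)&=\dv_\cM X-\mathsf S:\nabla X+O\big(|y|\be|\nabla X|+(|y|^2+|y|\sqrt\be)|X|\big).\label{divX}
\end{align}
For \eqref{divy}, note that $Dy$ is the identity on normal vectors and $-A_yJ_y^{-1}$ on horizontal ones, and that $\tr A_y=0$. For \eqref{divX}, the horizontal block of $D(J_yX)$ is
\[
a\mapsto J_y\nabla_{J_y^{-1}a}X-(\nabla_{J_y^{-1}a}A)_yX.
\]
Its trace is $\dv_\cM X+O(|y|^2|X|)$, by the Codazzi equation and minimality. The symmetric sum of the two mixed blocks is $O(|y||X|)$, and the normal block vanishes (compare \cite[Lemma 2.2]{OA1}).

Testing stationarity with $f^2y$ gives the first inequality below. The second is the mean value inequality, which applies because $\dv_P\nabla|y|^2\ge-C|y|^2$.
\begin{equation}\label{cacc}
\int f^2\be\dV\le C\int(f^2+|\nabla f|^2)|y|^2\dV,\qquad
|y(z)|^2\le\frac C{s^m}\int_{\B_s(z)}|y|^2\dV\quad(z\in\spt V).
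\end{equation}

Suppose that $V$ has been restricted to a normal cylinder $\{\p(z)\in\Omega,\ |y|<s\}$ in which $\sup_{\spt V}|y|<s$. We then define the following measures on $\Omega\subseteq\cM$:
\[
\mu=\p_\sharp\|V\|,\qquad\nu=\mu-Q\cH^m,\qquad\tau=\p_\sharp(\be\|V\|),\qquad U=\p_\sharp(|y|^2\|V\|).
\]
Fix $p=3m+21$. The next theorem is \cite[Lemma 2.5 and Theorem 3.1]{OA1}, restated in \cite[Section 3]{OA2}, in the case of a minimal reference surface. The rate proved there is better than every power of $|\log\delta|$.

\begin{thm}[Mass excess and signed excess, \cite{OA1}]\label{signed}
Let $\Omega=\cB_{8l}(x)$, assume $\mu(\Omega)\le Cl^m$, and let $\delta>0$ be sufficiently small.
\begin{itemize}
\item[(a)] If $(\tau+U)(\Omega)\le\delta l^m$, then $|\mu-q\cH^m|(\cB_{4l}(x))\le C(\tau+U)(\Omega)$ for some integer $q$.
\item[(b)] Suppose that $Q$ is an integer, that $(|\nu|+\tau+U)(\cB_{4l}(x))\le\delta l^m$, and that $l+\sup_{\spt V}|y|\le\delta^{1/5}$. Then every $w$ supported in $\cB_l(x)$ with $0\le w\le1$ and $\Lip w\le1/l$ satisfies
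\[
\int w\,d(2\nu-\tau-CU)\le|\log\delta|^{-p}\,\delta\,l^m.
\]
\end{itemize}
\end{thm}

\begin{lem}\label{glob}
There is $h_0>0$ with the following property. Let $x\in\cM$, $0<h\le h_0$ and $h^{1/4}\le\kappa\le1$. Restrict $V$ to $\{\varrho_x<(1+\kappa)r\}$ and suppose that $|y|\le hr$ on its support.

Then Theorem \ref{signed}(a) yields the same integer, the \emph{number of sheets}, for all centres in $\bar\cB_r(x)$ and all $l\in[h^{1/2}r,\kappa r/100]$. This integer equals $Q$ if $x\in Z$.

Suppose that the number of sheets is $Q$, and put $\cE=h^2/\kappa^2$. Then every $w$ supported in $\bar\cB_r(x)$ with $0\le w\le1$ and $\Lip w\le C/r$ satisfies
\begin{align}
\int w\,d|\nu|&\le C\int w\,d(\tau+U)+Ch^{1/2}\cE r^m,\label{g1}\\
\int w\,d(2\nu-\tau)&\le C\int w\,dU+C|\log h|^{-p}\cE r^m.\label{g2}
\end{align}
\end{lem}

\begin{proof}
By \eqref{cacc} we have $(\tau+U)(\cB_{8l})\le Chl^m$ for all the balls in the statement. The same holds for the balls centred at $x$ with $h^{1/2}r\le l\le r/100$. Balls with comparable radii and a substantial overlap have the same integer $q$, so $q$ is constant on this family. If $x\in Z$, then \eqref{pinch} gives $|q-Q|\le C(h_0+\eps_0)$. We may assume that this is less than $\dist(Q,\mathbb Z\setminus\{Q\})$, and then $q=Q$.

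Now take $l=h^{1/2}r$ and a partition of unity at scale $l$, with centres $x_j$ and bounded overlap. By \eqref{cacc},
\[
\sum_j(\tau+U)(\cB_{8l}(x_j))\le C\cE r^m.
\]
The oscillation of $w$ on each of these balls is $O(h^{1/2})$, so summing (a) gives \eqref{g1}. For \eqref{g2}, sum (b) with
\[
\delta_j=l^{-m}(|\nu|+\tau+U)(\cB_{4l}(x_j))+h^2\in[h^2,Ch].\qedhere
\]
\end{proof}

\section{Proof of the main results}\label{s:main}

We use the height $\bH(x,r)$ and the index $N(x,r)$ defined in Section \ref{s:freq}. The index bounds the doubling of $\bH(x,\cdot)$ at all scales below $r$, and it is nondecreasing in $r$.

\subsection{Doubling}
Let $r$ and $\cN$ be as in Theorem \ref{unif}, and let $x\in Z\cap\B_{2r}$. By inclusion of balls, $0<\bH(x,4er)\le Ce^{\cN}\bH(x,4r)$. Proposition \ref{doub} gives
\begin{equation}\label{top}
N(x,4r)\le C\cN\qquad\text{for }x\in Z\cap\B_{2r}.
\end{equation}
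This implies Theorem \ref{unif}(a).

\subsection{The polynomial bound}
Fix $\rho$, and let $K$ be given by Proposition \ref{pinched}. Let $F(M)$ be the least number such that, for each disc $B_s(o)$ with $\rho\le s\le\eps_0/K$, the set
\[
\{x\in Z\cap B_s(o):N(x,Ks)\le M\}
\]
can be covered by at most $F(M)(s/\rho)^{m-1}$ discs of radius $\rho$. It is finite because $\rho$ is fixed. Proposition \ref{bounded} gives $F(K)\le C$.

Let $M\ge K$. Discs with $s\le K^2\rho$ contribute at most a constant. In any other disc, the points with $N(x,s/K)\ge(1-1/K)M$ lie in at most $A^{m-1}/2$ discs of radius $s/A$, for some $A\in[2,K]$, by Proposition \ref{pinched}. We cover the remaining points by $CK^{2m}$ discs of radius $s/K^2$. Therefore
\[
F(M)\le\tfrac12F(M)+CF\big((1-1/K)M\big)+C.
\]
Iterating, $F(M)\le CM^\alpha$, with constants independent of $\rho$. Together with \eqref{top}, this proves Theorem \ref{unif}(b) for some $\alpha$.

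\subsection{The linear bound}
Let $m=2$. We use the cost of a square, defined in Section \ref{s:sub}, and the constants $\Lambda,A,\lambda_0$ of Proposition \ref{sub}. Put $C_1=\Lambda\lambda_0$.

Cover $Z\cap\B_r$ by boundedly many squares of side $r/100$, each of which meets this set. By \eqref{top} and Lemma \ref{costlem}, each has cost at most $C\cN$. Subdivide repeatedly into $A^2$ equal squares. We may assume that $\rho$ is one of the resulting side lengths. For a square $q$ of side $s\ge\rho$, let $\#(q)$ be the number of its descendants of side $\rho$ which meet $Z$.

By Lemma \ref{costlem} and Proposition \ref{bounded}, there is $F_0\ge1$ such that $\#(q)\le F_0s/\rho$ whenever $\cost(q)\le4AC_1$. We claim that, for every $q$,
\begin{equation}\label{ind}
\frac\rho s\,\#(q)\le F_0+AF_0\,(\cost(q)-C_1)_+.
\end{equation}
This gives Theorem \ref{unif}(b) with $\alpha=1$.

The claim is clear for $s=\rho$. In the inductive step we may assume that $q$ meets $Z$ and that $\cost(q)=|b|+\Lambda\lambda>4AC_1$, where $(b,\lambda)$ is an optimal pair. Apply Proposition \ref{sub} to the pair $(b,\max\{\lambda,\lambda_0\})$, and apply \eqref{ind} to the $A^2$ subsquares. We get
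\[
\frac\rho s\,\#(q)\le AF_0+AF_0\Big[(|b|-AC_1)_++\frac{\Lambda\lambda}2+\frac{C_1}2\Big].
\]
Either $|b|\ge AC_1$ or $\Lambda\lambda\ge3AC_1$. In both cases
\[
(|b|-AC_1)_++\frac{\Lambda\lambda}2\le\cost(q)-AC_1.
\]
Since $A\ge3$ and $C_1\ge1$, \eqref{ind} follows.

\subsection{Proof of Theorem \ref{main}}
After a rotation and a dilation, Assumption \ref{ass} holds. By the constancy theorem, $\spt V\cap\B_r\not\subseteq\cM$ for every $r$. Theorem \ref{unif}(a) gives $d<\infty$, and $d\ge1$ because $\dist(z,\cM)\le|z|$.

The sum of the numbers $\cN(20^{-j})-1$ telescopes, so $\cN(r')\le Cd$ for some $r'\le\eps_0^2$. By (a), $\cN(r)\le Cd$ for all $r\le r'/20$. Now apply (b).\qed

\part{Bounded frequency}\label{p1}

\section{First variations and doubling}\label{s:freq}

Fix $x\in Z$, and write $\varrho=\varrho_x$. Put
\[
X=\tfrac12\nabla d_\cM(\cdot,x)^2,\qquad\zeta=\zeta_x=J_yX+y,\qquad
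\phi=\tfrac18\Big(1-\frac{\varrho^2}{r^2}\Big)_+^4,\qquad\psi=\Big(1-\frac{\varrho^2}{r^2}\Big)_+^3.
\]
We define the following functions of $(x,r)$:
\begin{gather*}
\bH=r^{-m-2}\int\psi|y|^2\dV,\qquad
\bE=-r^{-m-2}\int\psi\,y\cdot P^\perp\zeta\dV,\\
\bG=r^{-m-2}\int\psi|P^\perp\zeta|^2\dV,\qquad
\bD=r^{-m}\int\phi\,\be\dV,\\
\bW=r^{-m}\Big(\int\phi\dV-Q\int_\cM\phi\Big).
\end{gather*}
When $\bH>0$ we set $\bI=\bE/\bH$, which plays the role of the frequency minus one. Note that $\bE^2\le\bG\bH$. A dot denotes $r\partial_r$.

\begin{prop}[First variation estimates]\label{var}
Let $0<\kappa\le1$ and $0<h\le2$, and suppose that $|y|\le hr$ on $\spt V\cap\{\varrho<(1+\kappa)r\}$. Assume that either $\kappa=1$ or $4h\le\min\{h_0,\kappa^4\}$, and put $\cE=h^2/\kappa^2$. Then $\bD+\bG+|\bE|+|\bW|\le C\cE$, and
\begin{gather}
|\dot\bW-\bG|\le Cr(\bD+\bH+h^{1/2}\cE),\label{v1}\\
|\dot\bH-2\bE|\le Cr\bH+Ch^2\big(r\cE+\min\{\cE,\bG(2r)\}\big),\label{v2}\\
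|\bD-\bH-\bE|\le Cr(\bH+h\cE),\label{v3}\\
-C(\bH+h^{1/2}\cE)\le2\bW\le\bE+Cr\bH+C(1+|\log h|)^{-p}\cE.\label{v4}
\end{gather}
Moreover, at every radius,
\begin{equation}\label{cone}
|\bW|+\bG+\int_0^r\bG\,\frac{ds}s\le C\eps_0,\qquad|\dot\bH|\le C\eps_0^{1/2}.
\end{equation}
\end{prop}

Set $k(t)=k_x(t)=-\frac12\log\bH(x,e^{-t})$. Then $k\ge-C$. Also $k'\ge-C$ wherever $k$ is finite, because $r^{m+2}\bH$ is nondecreasing. The \emph{index} is
\[
N(x,r)=\sup_{t\ge\log(1/r)}\big(k_x(t+1)-k_x(t)\big),
\]
with $N=\infty$ if $k_x$ is infinite somewhere.

\begin{prop}[Almost monotonicity]\label{doub}
Suppose that $k(t_0+1)<\infty$, and put $M_0=(k(t_0+1)-k(t_0))_+$. Then $k$ is finite everywhere, and
\[
k(t+s)-k(t)\le(1+C\eps_0)M_0\,s+C\qquad\text{for }t\ge t_0+1,\ 0\le s\le1.
\]
\end{prop}

\begin{cor}\label{flat}
If $N(x,r)<\infty$, then $|y|\le Cre^{-N(x,r)/2}$ on $\spt V\cap\B_{r/2}(x)$.
\end{cor}

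\section{Points of bounded index}\label{s:bdd}

Fix $N_0\ge1$. In this section and in its proofs, the constants and the smallness of $\eps_0$ may also depend on $N_0$. Section \ref{s:main} uses only values of $N_0$ determined by $m,n,Q$.

\begin{prop}\label{bounded}
For $\rho\le r_0$, the set $Z'=\{x\in Z\cap B_{r_0}(o):N(x,r_0)\le N_0\}$ can be covered by $C(r_0/\rho)^{m-1}$ discs of radius $\rho$.
\end{prop}

Put $r_1=r_0/1000$. We measure the failure of homogeneity by
\[
\Delta(x,r)=\frac\bG\bH-\bI^2=\frac1{r^{m+2}\bH}\int\psi\,|P^\perp\zeta+\bI y|^2\dV.
\]

\begin{lem}\label{defect}
Let $x\in Z'$. Then $\bD\ge\bH/2$ for $r\le10r_1$, and $\int_0^{10r_1}\Delta(x,r)\,\frac{dr}r\le C$.
\end{lem}

\begin{lem}\label{planes}
For $x'\in Z'$ and $r\le r_1$ there is an affine hyperplane $L_{x',r}\subseteq\R^m$ with the following property. If $x\in Z'$, $R\ge1$ and $|x-x'|\le Rr\le r_1$, then
\[
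\dist(x,L_{x',r})^2\le Cr^2R^C\big(\Delta(x,4Rr)+r^2\big).
\]
\end{lem}

\begin{lem}\label{entropy}
Let $\rho\le1$, and let $F$ be a $\rho$-separated subset of a unit ball of $\R^m$. Suppose that for $x,x'\in F$ and $r\in(0,1]$ we are given functions $\beta_x\ge0$ with $\int_0^\infty\beta_x\,\frac{ds}s\le B$ and affine hyperplanes $L_{x',r}$. Suppose also that
\[
\dist(x,L_{x',r})^2\le r^2R^a\beta_x(Rr)\qquad\text{whenever }R\ge1\text{ and }|x-x'|\le Rr.
\]
Then $\#F\le C(m,a,B)\,\rho^{1-m}$.
\end{lem}

\section{Proofs of the results of Part \ref{p1}}

\subsection{Proof of the results of Section \ref{s:freq}}

\begin{proof}[Proof of Proposition \ref{var}]
By \eqref{cacc},
\[
r^{-m}\int_{\{\varrho<(1+\kappa/2)r\}}\big(\be+|y|^2/r^2\big)\dV\le C\cE.
\]
Since $|P^\perp\zeta|\le C(r\sqrt\be+|y|)$, this bounds $\bD$, $\bG$ and $\bE$.

Let $\zeta'=\frac12\nabla\varrho^2=J_y^{-1}X+y$. Then $\zeta\cdot\zeta'=\varrho^2$ and $\nabla\phi=-\psi\zeta'/r^2$. The vector $\zeta'-\zeta$ is horizontal, so $|P^\perp(\zeta'-\zeta)|\le Cr|y|\sqrt\be$. Since $\nabla X=\mathrm{Id}+O(r^2)$, \eqref{divy} and \eqref{divX} give
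\[
\dv_P\zeta=\dv_\cM X+O(r\be+|y|^2/r).
\]

If $h\le h_0$, Lemma \ref{glob} applies. Let $\phi_0$ be the restriction of $\phi$ to $\cM$. On $\spt V$ we have $\phi_0-\phi=\psi|y|^2/(2r^2)+O(h^4)$. Hence
\begin{equation}\label{Wnu}
2\bW=2r^{-m}\int\phi_0\,d\nu-\bH+O(h^4).
\end{equation}
With \eqref{g1}, this gives $|\bW|\le C\cE$. That bound is trivial if $h>h_0$.

Test stationarity with $\phi\zeta$, and subtract $Q$ times the identity $\int_\cM\dv_\cM(\phi X)=0$. We obtain
\begin{align*}
\dot\bW={}&r^{-m-2}\int\psi\,P^\perp\zeta'\cdot P^\perp\zeta\dV+r^{-m}\int\phi\,(\dv_P\zeta-\dv_\cM X)\dV\\
&+r^{-m}\Big(\int\phi\,(\dv_\cM X-m)\dV-Q\int_\cM\phi\,(\dv_\cM X-m)\Big).
\end{align*}
The first term is $\bG+O(rh\cE)$, and the second is $O(r(\bD+\bH))$. The third is $O(r^2)$, which suffices if $h>h_0$. If $h\le h_0$, its absolute value is at most $Cr^2(r^{-m}\int\phi_0\,d|\nu|+\bH+h^4)$, and we use \eqref{g1}. This proves \eqref{v1}.

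Testing with $\psi|y|^2\zeta$ gives
\[
\dot\bH-2\bE=r^{-m-2}\int\psi|y|^2(\dv_P\zeta-m)\dV+6r^{-m-4}\int\Big(1-\frac{\varrho^2}{r^2}\Big)_+^2|y|^2\,P^\perp\zeta'\cdot P^\perp\zeta\dV,
\]
which implies \eqref{v2}. Testing with $\phi y$ gives
\[
\int\phi\dv_Py\dV=r^{-2}\int\psi\,(|y|^2-y\cdot P^\perp\zeta')\dV,
\]
which implies \eqref{v3}. So far we have only used that $\kappa=1$ or $h\le\min\{h_0,\kappa^4\}$.

If $4h>h_0$, then \eqref{v4} is trivial. Otherwise its upper bound follows from \eqref{Wnu}, \eqref{g2} and \eqref{v3}. For the lower bound, apply \eqref{v1}--\eqref{v3} at the radii $s\in[r/4,r]$, with $4h$ in place of $h$. Integrating \eqref{v2} and \eqref{v3} shows that
\[
\int_{r/4}^r\bD\,\frac{ds}s\le C\big(\bH(r)+h^{1/2}\cE\big).
\]
Hence $\bW(r)\ge\bW(r/4)-C(\bH(r)+h^{1/2}\cE)$ by \eqref{v1}. By \eqref{cacc}, $|y|^2\le Cr^2\bH(r)$ on $\spt V\cap\{\varrho<r/2\}$. So $|\bW(r/4)|\le C\bH(r)$, by the case $\kappa=1$.

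Finally, $|\bW|\le C\eps_0$ by \eqref{pinch}. Taking $\kappa=1$ and $h=2$ in \eqref{v1} gives $|\dot\bW-\bG|\le Cr$, which bounds the integral in \eqref{cone}. It also bounds $\bG$, since $\bG(r)\le C\bG(s)$ for $s\in[r,2r]$. The estimate of $\dot\bH$ follows from \eqref{v2} and $\bE^2\le\bG\bH$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{doub}]
Let $k_0$ be a large constant. By \eqref{cone} we may assume that
\begin{equation}\label{slow}
|k'|\le\tfrac12\qquad\text{wherever }k\le k_0+2.
\end{equation}
Call $t$ \emph{tame} if $k_0-1\le k(t)<\infty$ and
\[
k(t)-k\big(t-k(t)^{-3}\big)\le\log k(t).
\]

\textbf{Step 1: estimates at tame times.} Let $t$ be tame, $r=e^{-t}$ and $\kappa=k^{-3}/2$. By \eqref{cacc}, Proposition \ref{var} applies with $h^2=C\kappa^{-m-3}k^2\bH$. Then $\cE\le Ck^{3m+17}\bH$ and $|\log h|\ge k/2$. Put $\bJ=2\bW/\bH$ and $\delta=r+k^{-4}$. Using $\bG\ge\bI^2\bH$ and the choice of $p$, we obtain
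\begin{equation}\label{ode}
|k'-\bI|\le C\delta,\qquad-C\le\bJ\le\bI+C\delta,\qquad\bJ'\le-2\bI(\bI-\bJ)+C\delta(1+\bI_+).
\end{equation}
Here primes denote derivatives in $t$. We may assume $C\delta\le1/4$.

Consider an interval of tame times. Where $\bJ\ge2$ we have $k'\ge1$. At such times $\bJ'\le0$ if $\bI\ge\bJ+1$, and otherwise
\[
\bJ'\le C\delta\bI\le Ce^{-t}\bJ+Ck^{-4}k'.
\]
Apply Gronwall's inequality from $t_1$, or from the last time before $t$ at which $\bJ\le2$. We get
\begin{equation}\label{Jmon}
\bJ(t)\le(1+C\eps_0)\big(\bJ(t_1)_++3\big)\qquad\text{for }t\ge t_1.
\end{equation}

Next suppose that $\bJ\le M$ on an interval $[t,t+s]$ of tame times, where $M\ge2$ and $s\le1$. By \eqref{ode}, $\bJ'\le-M(\bI-M)$ where $\bI\ge M+1$, and $\bJ'\le CM$ elsewhere. Since $\bJ\ge-C$, integration gives $\int_t^{t+s}(\bI-M-1)_+\le C$. Therefore
\begin{equation}\label{incr}
k(t+s)-k(t)\le Ms+C.
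\end{equation}
None of these constants depends on $k_0$.

\textbf{Step 2: tameness persists.} We claim that if $k(a)<\infty$ and $k\ge k_0$ on $[a,a']$, then every time in $[a,a']$ is tame.

By \eqref{slow}, $k\ge k_0-1$ on $[a-1,a]$. Let $t_*$ maximize $t+1/k(t)$ on this interval. Then $t_*\ge a-1/2$, and
\[
k(t_*)-k(t)\le k(t_*)^2(t_*-t)\qquad\text{for }t\in[a-1,t_*].
\]
Thus $t_*$ is tame and $\bJ(t_*)\le k(t_*)^2+1$.

Suppose that all times in $[t_*,T]$ are tame. We check that $\bJ\le Ck^2$ there. If $\bJ\ge2$ on $[t_*,t]$, then $k(t)\ge k(t_*)$ and we apply \eqref{Jmon} with $t_1=t_*$. Otherwise \eqref{Jmon} gives $\bJ(t)\le C$.

On $[T-k(T)^{-3},T]$ we have $k\le k(T)+1$, because $k'\ge-C$. Use \eqref{incr} on the part of this interval after $t_*$, and the choice of $t_*$ on the part before it. We find
\[
k(T)-k\big(T-k(T)^{-3}\big)\le C<\log k(T),
\]
provided $k_0$ is large. So tameness continues beyond $T$. By \eqref{Jmon} and \eqref{incr}, $k$ cannot tend to infinity on a bounded interval of tame times. This proves the claim, and shows that $k$ is always finite.

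\textbf{Step 3: conclusion.} Let $t\ge t_0+1$ and $s\le1$. By \eqref{slow} we may assume that $k>k_0+1$ on $[t,t+s]$. Let $[a,t+s]$ be the largest interval of this form in $[t_0,t+s]$ on which $k\ge k_0$.

If $a=t_0$, the mean value theorem and \eqref{ode} give $t_1\in[t_0,t_0+1]$ with $\bJ(t_1)\le M_0+1$. If $a>t_0$, then $k(a)=k_0$, so $\bJ(a)\le1$ by \eqref{slow} and \eqref{ode}. In both cases \eqref{Jmon} and \eqref{incr} finish the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{flat}]
Take $t_0+1=\log(1/r)$ in Proposition \ref{doub}. Since $k\ge-C$, we get $N(x,r)\le2k(t_0+1)+C$. This means that $\bH(x,r)\le Ce^{-N(x,r)}$. Now use \eqref{cacc}.
\end{proof}

\subsection{Proof of the results of Section \ref{s:bdd}}

\begin{proof}[Proof of Lemma \ref{defect}]
The bound on the index and \eqref{cacc} allow us to use Proposition \ref{var} with $\kappa=1$ and $h^2$ comparable to $\bH$. Write $\omega(s)=(1+|\log s|)^{-2}$. We obtain $\bG+|\bE|+|\bW|\le C\bH$ and
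\begin{equation}\label{bdd}
|\dot\bW-\bG|\le C_2r\bH,\qquad\Big|\frac{\dot\bH}\bH-2\bI\Big|\le C\big(r+\bG(2r)\big),\qquad\frac{2\bW}\bH\le\bI+C\big(r+\omega(\bH)\big).
\end{equation}
Since $\Theta(x)\ge Q$, we have $\bW(0^+)\ge0$. Hence the function
\[
W=\bW+2C_2\int_0^r\bH\,ds
\]
satisfies $0<W\le C\eps_0$ and $\dot W\ge\bG$.

\textbf{Step 1: a lower bound for $\bI$.} Let $s$ maximize $s^{1/2}\bH(s)$ on $(0,r]$. At this radius $0\le W-\bW\le Cs\bH$. So $\bI\ge-C(s+\omega(\bH))$ by \eqref{bdd}. We also have $|\bI|\le C(\eps_0/\bH)^{1/2}$ by \eqref{cone}.

For small $\eps_0$, one of these two bounds gives $\bI(s)\ge-1/10$. By \eqref{bdd}, $s^{1/2}\bH$ then has positive derivative at $s$, which forces $s=r$. Thus $\bI\ge-1/10$ and $W-\bW\le Cr\bH$ at every radius. In particular \eqref{v3} gives $\bD\ge\bH/2$.

\textbf{Step 2: the integral.} Put $J=2W/\bH\in(0,C]$. By \eqref{bdd},
\[
\dot J\ge2\Delta+2\bI(\bI-J)-C\big(r+\bG(2r)\big),\qquad J\le\bI+C_3\big(r+\omega(\bH)\big).
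\]
Let $\vartheta=C_4\,\omega(W)$, where $C_4\ge1$ is large. The function $\vartheta$ is bounded and nondecreasing. Moreover $\vartheta\dot W/W$ has bounded integral with respect to $dr/r$, because $\int_0^1\omega(s)\,ds/s=1$.

Where $J\le\vartheta$ we have
\[
\Delta\le\frac\bG\bH=\frac{J\bG}{2W}\le\frac{\vartheta\dot W}W.
\]

Where $J>\vartheta$ we have $\bH\le2W/\omega(W)\le W^{1/2}$. Hence $C_3\,\omega(\bH)\le\vartheta/2$ if $C_4$ is large. If $J\le4C_3r$, then $\bI(\bI-J)\ge-Cr$. If instead $J>4C_3r$, then $\bI\ge J/4$, and so
\[
0<\bI\le\frac{4\bI^2}J\le\frac{2\dot W}W,\qquad\bI(\bI-J)\ge-\bI\Big(C_3r+\frac\vartheta2\Big).
\]
In both cases, on $\{J>\vartheta\}$,
\[
2\Delta\le r\partial_r(J-\vartheta)_++\dot\vartheta+C\Big(r+\bG(2r)+\frac{\vartheta\dot W}W\Big).
\]
The derivative of the bounded function $(J-\vartheta)_+$ vanishes almost everywhere outside this set. Integrating and using \eqref{cone} proves the lemma.
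\end{proof}

\begin{proof}[Proof of Lemma \ref{planes}]
Write $\bH=\bH(x',r)$ and $\bD=\bD(x',r)$. Consider the Hilbert space of vector fields with norm
\[
\|f\|^2=\frac1{r^m\bH}\int_{\{\varrho_{x'}<r\}}|f|^2\dV.
\]
By doubling and \eqref{cacc}, we have $\|\sqrt\be\|\le C$ and $1\le\|y/r\|\le C$, and $|y|^2\le Cr^2\bH$ on the domain of integration.

Let $\Pi$ be the orthogonal projection of this space onto the complement of $y$. For $a\in\R^m$, let $\partial_a$ be the tangent field of $\cM$ with constant coordinates $a$. Define the linear map $Ta=\Pi P^\perp\partial_a$.

\textbf{Step 1: $\|T\|\ge c$.} Suppose that $\|T\|\le\delta$. Then there is $\gamma\in\R^m$ with $|\gamma|\le C$ such that
\[
P^\perp\partial_a=-(\gamma\cdot a)\,y/r+f_a,\qquad\|f_a\|\le\delta|a|.
\]
As $\partial_a\cdot y=0$, we have $|P^\perp\partial_a|^2=\partial_a\cdot f_a$. Hence $\bD\le C\delta\bH^{1/2}$, and Lemma \ref{defect} gives $\bH\le C\delta^2$.

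Let $\xi$ be the coordinate vector of $\p(z)-x'$ divided by $r$, and put
\[
\Xi=r^{-m-2}\int\psi\,(\gamma\cdot\xi)|y|^2\dV.
\]
Write $\approx$ for equality up to $O((\delta+\eps_0)\bH)$. By \eqref{v3},
\[
\bD\approx r^{-m-2}\int\psi\,\big(|Py|^2-y\cdot P^\perp J_yX\big)\dV\approx\Xi.
\]
Now test stationarity with $\phi|y|^2\partial_\gamma$. We have $\dv_P\partial_\gamma=O(1)$ and
\[
\zeta'\cdot P\partial_\gamma=r\,\gamma\cdot\xi+O\big(\eps_0r+r\be+|y|\sqrt\be\big).
\]
It follows that
\[
\Xi\approx-2r^{-m-1}\int\phi\,y\cdot P^\perp\partial_\gamma\dV\approx2|\gamma|^2r^{-m-2}\int\phi|y|^2\dV\approx2\bD.
\]
Thus $\bD\approx0$. For small $\delta$ and $\eps_0$ this contradicts $\bD\ge\bH/2$.

\textbf{Step 2: the hyperplane.} By Step 1 there is $f$ with $\|f\|=1$ such that the affine function
\[
\ell(x)=\big\langle T(x-x')-\Pi P^\perp\zeta_{x'},f\big\rangle
\]
satisfies $|\nabla\ell|\ge c$. Set $L_{x',r}=\{\ell=0\}$.

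Let $x$ and $R$ be as in the statement. On $\{\varrho_{x'}<r\}$ the vector $\zeta_{x'}-\zeta_x-\partial_{x-x'}$ is horizontal and has length $O(R^2r^2)$. Therefore
\[
|\ell(x)|\le\|\Pi P^\perp\zeta_x\|+CR^2r^2\le\|P^\perp\zeta_x+\bI(x,4Rr)\,y\|+CR^2r^2.
\]
Since $\{\varrho_{x'}<r\}\subseteq\{\varrho_x<3Rr\}$, the square of the last norm is at most
\[
Cr^2R^{m+2}\,\frac{\bH(x,4Rr)}{\bH(x',r)}\,\Delta(x,4Rr).
\]
Finally, $\bH(x,4Rr)\le C\bH(x',10Rr)\le CR^C\bH(x',r)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{entropy}]
Let $\mathsf X$ be uniformly distributed on $F$, and let $\mathsf G$ be an independent standard Gaussian vector. Let $f_t$ be the density of $\mathsf Y=\mathsf X+\sqrt t\,\mathsf G$. Consider the entropy and the Fisher information,
\[
\mathcal S=-\int f_t\log f_t,\qquad\mathcal F=\int f_t|\nabla\log f_t|^2.
\]
They satisfy the classical identities of de Bruijn and McKean (see \cite{Vil}):
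\[
\mathcal S'=\tfrac12\mathcal F,\qquad\mathcal F'=-\int f_t\,|\nabla^2\log f_t|^2.
\]
Differentiating the finite sum which defines $f_t$ gives
\[
t\nabla^2\log f_t(\mathsf Y)=-\mathrm{Id}+t^{-1}\operatorname{Cov}(\mathsf X\mid\mathsf Y).
\]

Let $t\le1$, and let $x'$ be a point of $F$ nearest to $\mathsf Y$. Put $L=L_{x',\sqrt t}$, and let $v$ be a unit normal to $L$. Both $L$ and $v$ are functions of $\mathsf Y$. Hence
\[
t^2|\nabla^2\log f_t(\mathsf Y)|^2\ge\Big(1-\frac1t\operatorname{Var}(v\cdot\mathsf X\mid\mathsf Y)\Big)^2\ge1-\frac2t\,\mathbb E\big[\dist(\mathsf X,L)^2\mid\mathsf Y\big].
\]
We have $|\mathsf X-x'|\le R\sqrt t$ with $R=1+2|\mathsf G|$. Therefore
\[
-\mathcal F'(t)\ge\frac{1-2\beta(t)}{t^2},\qquad\text{where }\beta(t)=\mathbb E\big[R^a\beta_{\mathsf X}(R\sqrt t)\big].
\]
Note that $\int_0^1\beta\,dt/t\le2B\,\mathbb ER^a$. Integrating twice, and using $\mathcal F(1)\ge0$, we obtain
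\[
\mathcal S(1)-\mathcal S(\rho^2)\ge\log\frac1\rho-\frac12-2B\,\mathbb ER^a.
\]
Now $\mathcal S(1)\le C(m)$, because $\mathsf Y$ has bounded variance. Since $F$ is $\rho$-separated, $f_{\rho^2}\le C(m)/(\rho^m\#F)$. So $\mathcal S(\rho^2)\ge\log(\rho^m\#F)-C(m)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bounded}]
It suffices to bound the size of a $\rho$-separated subset of $Z'$ which lies in a disc of radius $r_1\ge\rho$. Define
\[
\beta_x(s)=\begin{cases}C\big(\Delta(x,4s)+s^2\big)&\text{if }s\le r_1,\\ C(r_1/s)^2&\text{if }s>r_1.\end{cases}
\]
By Lemma \ref{defect}, $\int_0^\infty\beta_x\,ds/s\le C$.

For $Rr\le r_1$, the distance bound required by Lemma \ref{entropy} is Lemma \ref{planes}. Taking $x=x'$ and $R=1$ there, and using $\Delta\le C$, we get $\dist(x',L_{x',r})\le Cr$. So $\dist(x,L_{x',r})\le Cr_1$ for every $x$ in the disc, which settles the case $Rr>r_1$. Now rescale by $r_1$ and apply Lemma \ref{entropy}.
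\end{proof}

\part{Large frequency}\label{p2}

\section{Growth profiles}\label{s:prof}

Consider pairs $(V_i,\cM_i)$ which satisfy Assumption \ref{ass} with $\eps_0=\eps_i\to0$. Let $x_i\in Z_i$, $r_i>0$, $b_i\in\R^m$, $\lambda_i\to\infty$ and $R_i\to R\in[200,\infty]$. Put $\Gamma_i=|b_i|+\lambda_i$. Assume that, for some fixed $c>0$,
\begin{equation}\label{seq}
r_i|b_i|\le\lambda_i,\qquad|y|\le r_ie^{-c\Gamma_i}\quad\text{on }\spt V_i\cap\B_{R_ir_i}(x_i).
\end{equation}
Let $U_i$ be the measure $U$ of this part of $V_i$. We use the coordinates $\xi=(x-o_i)/r_i$, where $|o_i-x_i|\le r_i$.

Let $\Omega\subseteq B_{R/2}$ be open. Let $u_i$ be a positive multiple of $e^{-2b_i\cdot\xi}U_i$ such that $\log u_i(F)\le C(F)\lambda_i$ for every compact $F\subseteq\Omega$. Pass to a subsequence along which $(2\lambda_i)^{-1}\log u_i(B)$ converges in $[-\infty,\infty)$ for each rational open ball $B\Subset\Omega$. The \emph{profile} is
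\[
\Phi(\xi)=\inf_{B\ni\xi}\ \lim_i\frac1{2\lambda_i}\log u_i(B).
\]
It is upper semicontinuous. Let $\varphi$ be continuous, $O\subseteq\Omega$ open and $F\subseteq\Omega$ compact. Using one small ball for the first inequality, and a finite cover by small balls for the second, we get
\begin{equation}\label{ldp}
\begin{aligned}
\liminf_i\frac1{2\lambda_i}\log\int_Oe^{-2\lambda_i\varphi}\,du_i&\ge\sup_O(\Phi-\varphi),\\
\limsup_i\frac1{2\lambda_i}\log\int_Fe^{-2\lambda_i\varphi}\,du_i&\le\max_F(\Phi-\varphi).
\end{aligned}
\end{equation}

\begin{prop}\label{visc}
Let $\varphi$ be smooth, and suppose that $\Phi-\varphi$ has a finite local maximum at $\xi_0$. Suppose that the vectors $b_i/\lambda_i+\nabla\varphi(\xi_0)$ stay away from $0$ and that their directions converge to a unit vector $v$. Then there is a unit vector $v'\perp v$ such that
\[
D^2\varphi(\xi_0)(v,v)+D^2\varphi(\xi_0)(v',v')\ge0.
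\]
\end{prop}

\begin{cor}\label{subh}
If $m=2$, $\Omega$ is connected and $\Phi\not\equiv-\infty$, then $\Phi$ is subharmonic.
\end{cor}

\section{Subdivision}\label{s:sub}

\begin{prop}[Points of almost constant index]\label{pinched}
There is $K\ge2$ such that the following holds if $Kr\le\eps_0\le1/K$ and $M\ge K$. For some $A\in[2,K]$, the set
\[
\big\{x\in Z\cap B_r(o):N(x,Kr)\le M,\ N(x,r/K)\ge(1-1/K)M\big\}
\]
can be covered by at most $A^{m-1}/2$ discs of radius $r/A$.
\end{prop}

For the rest of this section $m=2$. Let $q$ be a coordinate square with centre $o$ and side $r$. Put $\xi=(x-o)/r$ and
\[
U_r=\p_\sharp\big(|y|^2\,\mathbf 1_{\{|y|<50r\}}\|V\|\big).
\]
A pair $(b,\lambda)\in\R^2\times[0,\infty)$ is \emph{admissible} for $q$ if
\[
r|b|\le\lambda\qquad\text{and}\qquad\int_{\{|\xi|<50\}}e^{-2b\cdot\xi}\,dU_r\le e^{2\lambda}\int_{\{|\xi|<2\}}e^{-2b\cdot\xi}\,dU_r.
\]
Increasing $\lambda$ preserves admissibility. We define $\cost(q)$ as the minimum of $|b|+\Lambda\lambda$ over all admissible pairs. Here $\Lambda\ge1$ is an absolute constant, fixed in the proof of Proposition \ref{sub}. We consider only squares in which every point of $Z$ has finite index.

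\begin{lem}\label{costlem}
If $x\in Z\cap q$, then $\cost(q)\le C(1+N(x,400r))$ and $N(x,r)\le C(1+\cost(q))$.
\end{lem}

\begin{prop}\label{sub}
There are an integer $A\ge3$ and a number $\lambda_0\ge1$ such that the following holds for small $\eps_0$. Suppose that $q$ meets $Z$. Let $(b,\lambda)$ be admissible for $q$, with $\lambda\ge\lambda_0$ and $|b|+\lambda\le2\cost(q)$. Then the $A^2$ equal subsquares $q_j$ of $q$ satisfy
\[
\cost(q_j)\le\frac{|b|}A+d_j,\qquad\text{where }d_j\ge0\text{ and }\sum_jd_j\le\frac{A\Lambda\lambda}2.
\]
\end{prop}

\section{Proofs of the results of Part \ref{p2}}

\subsection{Proof of the results of Section \ref{s:prof}}

\begin{proof}[Proof of Proposition \ref{visc}]
We drop the index $i$ and divide all lengths by $r_i$. This only improves the errors in \eqref{divy} and \eqref{divX}. Constants may now depend on $\varphi$ and on the sequence, but not on $i$.

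Suppose that the conclusion fails. Adding $|\xi-\xi_0|^4$ to $\varphi$, we may assume that the maximum is strict. There are $a\in\R$ and $\delta>0$ such that, at $\xi_0$,
\[
D^2\varphi(v,v)\le-a-3\delta,\qquad D^2\varphi(v',v')\le a-3\delta\quad\text{for all unit }v'\perp v.
\]

\textbf{Step 1: the weight.} Put $w_0=-b\cdot\xi-\lambda\varphi$. By \eqref{seq}, the covariant derivatives of $b\cdot\xi$ of orders $2$, $3$ and $4$ are $O(\eps_i\lambda)$. Hence there is a small disc $B_s=B_s(\xi_0)$ on which, for large $i$,
\[
c\Gamma\le|\nabla w_0|\le C\Gamma,\qquad|\nabla^jw_0|\le C\lambda\quad(j=2,3,4),
\]
and
\begin{equation}\label{pc}
\begin{gathered}
2\nabla w_0\otimes\nabla w_0+\nabla^2w_0+a\lambda\,\mathrm{Id}\ge0,\\
\nabla^2w_0(\nabla w_0,\nabla w_0)-a\lambda|\nabla w_0|^2\ge\delta\lambda|\nabla w_0|^2.
\end{gathered}
\end{equation}
To see the first inequality, note that the form is at least $\delta\lambda$ on $(\nabla w_0)^\perp$ and at least $c\Gamma^2$ in the direction of $\nabla w_0$, while the mixed terms are $O(\lambda)$.

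Define
\[
\cA=\int_{B_{s/2}}e^{2w_0}\,dU,\qquad\cA'=\int_{B_s\setminus B_{s/4}}e^{2w_0}\,dU.
\]
By \eqref{ldp} and the strictness of the maximum, $\cA>0$ and $\cA'\le e^{-c\lambda}\cA$ for large $i$.

On discs of radius $1/\Gamma$ the oscillation of $w_0$ is bounded. By \eqref{seq} and Lemma \ref{glob}, the number of sheets over these discs is $Q$. So \eqref{cacc} and Theorem \ref{signed}(a) give
\begin{equation}\label{wc}
\int_{B_{3s/4}}e^{2w_0}\,d(\tau+|\nu|)\le C\Gamma^2\cA,\qquad\int_{B_{3s/4}\setminus B_{s/2}}e^{2w_0}\,d\tau\le C\Gamma^2\cA'.
\end{equation}

Take $\eta\in C_c^\infty(B_{3s/4})$ with $0\le\eta\le1$ and $\eta=1$ on $B_{s/2}$. On $\{\eta>0\}$ put
\[
w=w_0+10\log\eta,\qquad g=\nabla w,\qquad\theta=|g|^2+\tfrac12\Delta w.
\]
In this proof $\Delta$ is the Laplacian of $\cM$. Write $\langle\sigma\rangle=\int e^{2w}\,d\sigma$ for a measure $\sigma$. Thanks to the factor $\eta^{20}$, all test functions and fields in Step 2 are smooth.

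\textbf{Step 2: the Carleman identity.} Let $S=\p_\sharp(\mathsf S\|V\|)$, and let $Y$ be the push-forward under $\p$ of the horizontal part of $Py\,\|V\|$. Test stationarity with $J_yX$, $fy$ and $|y|^2J_yX$. By \eqref{divy} and \eqref{divX},
\begin{equation}\label{three}
\begin{gathered}
\int\dv X\,d\nu\simeq\int\nabla X:dS,\qquad\int f\,d\tau\simeq-\int\nabla f\cdot dY,\\
\int\dv X\,dU\simeq-2\int X\cdot dY.
\end{gathered}
\end{equation}
Here $\simeq$ will mean equality up to $O(\Gamma^2\cA)$, which we now justify. The only errors that are quadratic in $(|y|,\sqrt\be)$ are $(|y|^2+|y|\sqrt\be)|X|$ in the first identity and $|y|^2|f|$ in the second. We shall use these two identities with $|X|\le C\Gamma e^{2w_0}$ and $|f|\le C\Gamma^2e^{2w_0}$, so \eqref{wc} bounds both errors by $C\Gamma^2\cA$. Every other error has an additional factor $|y|\le e^{-c\Gamma}$ and is $O(\Gamma^Ce^{-c\Gamma}\cA)$.

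Consider the tensor measure
\[
\tilde S=S+Y\otimes g+g\otimes Y+U\,g\otimes g.
\]
It is nonnegative, because $\tilde S(X,X)=\p_\sharp(|P^\perp X-(g\cdot X)y|^2\|V\|)$. For the symmetric tensors $T=\mathrm{Id}$ and $T=2g\otimes g+\nabla^2w$, the third identity in \eqref{three} gives
\begin{equation}\label{conj}
\langle T:S\rangle\simeq\langle T:\tilde S\rangle+\big\langle(T(g,g)+\dv(Tg))\,U\big\rangle.
\end{equation}
The second and third identities together give $\int f\,d\tau\simeq\frac12\int\Delta f\,dU$. Taking $f=\lambda e^{2w}$, and using \eqref{conj} with $T=\mathrm{Id}$ multiplied by $\lambda$, we get
\begin{equation}\label{c1}
\lambda\langle\tr\tilde S\rangle\simeq\lambda\langle|g|^2U\rangle.
\end{equation}

Now let $T=2g\otimes g+\nabla^2w$. The first identity in \eqref{three}, with $X=e^{2w}g$, reads $\langle T:S\rangle\simeq\langle2\theta\nu\rangle$. The choice $f=e^{2w}\theta$ gives
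\[
\langle\theta\tau\rangle\simeq\big\langle(2|g|^2\theta+\theta\Delta w+2g\cdot\nabla\theta+\tfrac12\Delta\theta)\,U\big\rangle.
\]
Moreover,
\[
T(g,g)+\dv(Tg)=2|g|^4+2|g|^2\Delta w+5\nabla^2w(g,g)+\tfrac12\Delta|g|^2.
\]
Inserting these three formulas in \eqref{conj}, we arrive at
\begin{equation}\label{c2}
\big\langle T:\tilde S+\nabla^2w(g,g)\,U\big\rangle\simeq\langle\theta(2\nu-\tau)\rangle+\big\langle\big(\tfrac12(\Delta w)^2+g\cdot\nabla\Delta w+\tfrac14\Delta^2w\big)U\big\rangle.
\end{equation}

\textbf{Step 3: conclusion.} The last term of \eqref{c2} is $O(\Gamma^2\cA)$. We claim that also $\langle\theta(2\nu-\tau)\rangle\le C\Gamma^2\cA$.

We have $\theta\ge0$ where $\eta\ge\Gamma^{-1/2}$. Elsewhere $e^{2w}|\theta|\le Ce^{2w_0}$, so \eqref{wc} controls the contribution of $\theta_-$.

To treat $\theta_+$, split $e^{2w}\theta_+$ by a partition of unity on discs $B$ of radius $1/\Gamma$. On each disc apply \eqref{g2} with $\kappa=1$ and with the normalized height $h_B$ over the doubled disc. By \eqref{cacc} and \eqref{seq},
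\[
h_B^2\,\Gamma^{-m}\le C\Gamma^2U(4B),\qquad|\log h_B|\ge c\Gamma.
\]
So each disc contributes at most $C\Gamma^2\int_{4B}e^{2w_0}\,dU$. (If $h_B=0$, let $h\to0$ in \eqref{g2}.) This proves the claim.

Adding $a$ times \eqref{c1} to \eqref{c2} therefore gives
\[
\big\langle(T+a\lambda\,\mathrm{Id}):\tilde S+\big(\nabla^2w(g,g)-a\lambda|g|^2\big)U\big\rangle\le C\Gamma^2\cA.
\]
By \eqref{pc}, the disc $B_{s/2}$ contributes at least $c\lambda\Gamma^2\cA$ to the left side. Outside this disc we discard the nonnegative term $2\tilde S(g,g)$. By \eqref{wc}, what remains there is at least $-C\lambda\Gamma^2\cA'$. Dividing by $\Gamma^2\cA$, we obtain $c\lambda\le C+C\lambda e^{-c\lambda}$. This is false for large $i$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{subh}]
Suppose not. Then $\Phi-\varphi$ has a finite strict local maximum at some $\xi_0$, for a quadratic polynomial $\varphi$ with negative Laplacian and invertible Hessian. The sum in Proposition \ref{visc} is the Laplacian when $m=2$. Applying that proposition along subsequences, we see that $b_i/\lambda_i\to-\nabla\varphi(\xi_0)$.

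For small $a\in\R^2$, the function $\Phi-\varphi(\cdot-a)+\nabla\varphi(\xi_0)\cdot a$ attains its maximum over a fixed small closed disc about $\xi_0$ at an interior point. By the same argument, the gradient of $\varphi(\cdot-a)$ at that point equals $\nabla\varphi(\xi_0)$. So the point is $\xi_0+a$.

It follows that $\tilde\Phi=\Phi-\nabla\varphi(\xi_0)\cdot\xi$ is finite near $\xi_0$ and satisfies
\[
\tilde\Phi(\xi)-\tilde\Phi(\xi')\le C|\xi-\xi'|^2
\]
for all $\xi,\xi'$ near $\xi_0$. Hence $\tilde\Phi$ is constant there. This forces $D^2\varphi\ge0$, a contradiction.
\end{proof}

\subsection{Proof of the results of Section \ref{s:sub}}

\begin{proof}[Proof of Proposition \ref{pinched}]
Suppose that the statement fails along a sequence with $K_i\to\infty$ and $M_i\ge K_i$. Let $\Sigma_i$ be the corresponding sets, and fix $x_i\in\Sigma_i$. In the coordinates $\xi=(x-x_i)/r_i$, we may assume that $\Sigma_i$ converges in the Hausdorff distance to a compact set $\Sigma$.

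Let $x\in\Sigma_i$, and let $t-\log(1/r_i)$ range over a bounded interval. Proposition \ref{doub} and $N(x,K_ir_i)\le M_i$ give
\[
k_x(t+s)-k_x(t)\le M_is+o(M_i)\qquad\text{for }0\le s\le1.
\]
The same proposition with $t_0=t$, and the lower bound on $N(x,r_i/K_i)$, give $k_x(t+1)-k_x(t)\ge M_i-o(M_i)$. Hence, uniformly in $x$, $t$ and $s$,
\begin{equation}\label{lin}
k_x(t+s)-k_x(t)=M_is+o(M_i).
\end{equation}

By Corollary \ref{flat}, \eqref{seq} holds with $b_i=0$, $\lambda_i=M_i$ and $R_i=K_i/2$. Normalize $u_i$ by $u_i(B_1)=1$. By \eqref{lin},
\[
\lim_i\frac1{2M_i}\log u_i(B_s(\xi))=\log s+c(\xi)\qquad\text{for }\xi\in\Sigma,\ s>0.
\]
Comparing $B_s(\xi)$ with discs centred at $0$ and letting $s\to\infty$ shows that $c(\xi)=0$.

By \eqref{ldp}, the profile therefore satisfies $\Phi\le\log\dist(\cdot,\Sigma)$, and $\max_{\bar B_s(\xi)}\Phi\ge\log s$ for $\xi\in\Sigma$. So for every $\xi\in\Sigma$ and $s>0$ there is a point $\xi_s$ with
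\[
|\xi_s-\xi|=\dist(\xi_s,\Sigma)=s,\qquad\Phi(\xi_s)=\log s.
\]
Letting $s\to\infty$, we find that $\Sigma$ has a supporting hyperplane at each of its points. Thus $\Sigma$ lies on the boundary of its convex hull, and so in finitely many Lipschitz graphs.

We claim that $\cH^{m-1}(\Sigma)=0$. Otherwise, choose a point $\xi\in\Sigma$ at which one of these graphs is differentiable and $\Sigma$ has density one in that graph. As $s\to0$, every point of the tangent hyperplane is a limit of points of $(\Sigma-\xi)/s$. Along a subsequence, $(\xi_s-\xi)/s$ therefore converges to a unit normal $v$ of this hyperplane.

Put $\Phi_s(\xi')=\Phi(\xi+s\xi')-\log s$. Near $v$ we have $\Phi_s(\xi')\le\log(\xi'\cdot v)+o(1)$ uniformly, and $\Phi_s$ vanishes at $(\xi_s-\xi)/s$. Let
\[
\varphi(\xi')=\log(\xi'\cdot v)+\tfrac1{10}|\xi'-v|^2.
\]
Then $\Phi_s-\varphi$ has finite local maxima at points tending to $v$. At $v$ we have $\nabla\varphi=v$ and
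\[
D^2\varphi(v,v)+D^2\varphi(v',v')=-\tfrac35\qquad\text{for every unit }v'\perp v.
\]
For small $s$ this contradicts Proposition \ref{visc}, and the claim is proved.

A compact $\cH^{m-1}$-null subset of finitely many Lipschitz graphs can be covered by $o(A^{m-1})$ discs of radius $1/(2A)$, as $A\to\infty$. Fix $A\ge2$ for which $A^{m-1}/2$ such discs cover $\Sigma$. The doubled discs cover $\Sigma_i$ for large $i$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{costlem}]
We have
\[
U_r(B_{50r}(o))\le Cr^4\bH(x,200r),\qquad U_r(B_{2r}(o))\ge r^4\bH(x,r).
\]
Taking $b=0$ gives the first inequality.

For the second we may assume that $N(x,r)$ is large. Corollary \ref{flat} then gives $|y|\le r$ on $\spt V\cap\B_{200r}(x)$. Hence, for an optimal pair $(b,\lambda)$,
\[
r^4\bH(x,5er)\le U_r(B_{50r}(o))\le e^{104|b|+2\lambda}\,U_r(B_{2r}(o))\le Ce^{C\cost(q)}r^4\bH(x,5r).
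\]
Now apply Proposition \ref{doub}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sub}]
\textbf{Step 1: subharmonic functions.} Let $\Phi\le0$ be subharmonic on $B_{50}\subseteq\R^2$, with $\max_{\bar B_2}\Phi\ge-1$. The constants in this step are absolute. By the Riesz decomposition, on $B_2$ the function $\Phi$ is the sum of the logarithmic potential of a measure of mass at most $C$ and a harmonic function with $C^2$ norm at most $C$.

Let $A\ge100$, and let $\xi_j$ be the centres of the $A^2$ subsquares of $[-\frac12,\frac12]^2$. Let $\ell_j$ be the $L^2$ projection of $\Phi$ onto affine functions on $B_{100/A}(\xi_j)$. Put $a_j=\nabla\ell_j$, and let $\delta_j$ be the mean of $|\Phi-\ell_j|$ on this disc.

For the function $\log|\cdot-\xi'|$ the corresponding quantities satisfy
\[
|a_j|\le\frac{CA}{1+A|\xi_j-\xi'|},\qquad\delta_j\le\frac C{(1+A|\xi_j-\xi'|)^2}.
\]
For the harmonic part they satisfy $|a_j|\le C$ and $\delta_j\le CA^{-2}$. By linearity of the projection, for $\Phi$ we obtain
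\begin{equation}\label{sums}
\sum_j|a_j|\le CA^2,\qquad\sum_j\delta_j\le C\log A.
\end{equation}
The sub-mean value inequality, and the fact that a supremum is at least a mean, give
\begin{equation}\label{osc}
\max_{\bar B_{50/A}(\xi_j)}(\Phi-\ell_j)-\sup_{B_{2/A}(\xi_j)}(\Phi-\ell_j)\le C_5\delta_j.
\end{equation}
Set $\sigma_j=C_5\delta_j+A^{-2}(1+|a_j|)$. By \eqref{sums},
\begin{equation}\label{choice}
\sum_j\Big(\frac{|a_j|}A+\Lambda\sigma_j\Big)\le C_6A+C_6\Lambda\log A\le\frac{A\Lambda}2,
\end{equation}
if we fix $\Lambda=4C_6$ and then take $A$ large.

\textbf{Step 2: compactness.} Suppose that, with these $\Lambda$ and $A$, the statement fails along a sequence with $\eps_i\to0$ and $\lambda_i\to\infty$. Choose a point $x_i\in Z_i$ in the $i$-th square. By Lemma \ref{costlem},
\[
|b_i|+\lambda_i\le C\big(1+N(x_i,400r_i)\big).
\]
Corollary \ref{flat} then gives \eqref{seq} with $R_i=200$. In particular, for large $i$ the measures $U_{r_i}$ and $U_{r_i/A}$ both agree with $U_i$ on $\{|\xi|<50\}$.

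Normalize $u_i$ by $u_i(B_{50})=1$. By admissibility and \eqref{ldp}, the profile satisfies $\Phi\le0$ on $B_{50}$ and $\max_{\bar B_2}\Phi\ge-1$. It is subharmonic by Corollary \ref{subh}, so Step 1 applies to it.

We claim that for large $i$ the pair
\[
\Big(\frac{b_i+\lambda_ia_j}A,\ \lambda_i\sigma_j\Big)
\]
is admissible for the $j$-th subsquare. The integral condition follows from \eqref{ldp} with $\varphi=\ell_j$ and from \eqref{osc}, since $\sigma_j>C_5\delta_j$. The other condition holds because
\[
\frac{r_i}A\cdot\frac{|b_i+\lambda_ia_j|}A\le\lambda_iA^{-2}(1+|a_j|).
\]
By \eqref{choice}, the conclusion of the proposition therefore holds with $d_j=\lambda_i(|a_j|/A+\Lambda\sigma_j)$. This is a contradiction.
\end{proof}

\end{document}
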